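\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{corollaryi}[theoremi]{Corollary}

\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\sU}{{\mathscr U}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}

\title{Countable dimension and almost finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that free actions of countably infinite amenable groups on countable-dimensional
compact metrizable spaces are almost finite. More generally, a free action of such a group on
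any compact metrizable space is almost finite if and only if some closed countable-dimensional
set has positive measure for every invariant probability measure. Along the way we show that
every action of a countable amenable group on a compact metrizable space has $5$-comparison,
with no assumption of freeness, minimality, or finite dimension.
\end{abstract}

\maketitle

\section{Introduction}

To tile a compact space by dynamical towers one has to cut the space along sets that invariant
measures do not see, and then absorb what is left over into the towers.
These two tasks correspond to the small boundary property and to comparison.
Kerr and Szab\'o showed that, for free actions of infinite amenable groups, the two together
amount to almost finiteness \cite{KerSza20}. For minimal actions this in turn yields
$\cZ$-stability of the crossed product \cite{Ker20}.

Some restriction on the space or the dynamics is unavoidable. There are free minimal $\Zb$-actions
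whose crossed products are not $\cZ$-stable \cite{GioKer10}. There are also free isometric $\Zb$-actions,
necessarily of mean dimension zero, which lack the marker property and so are not almost
finite \cite{DraLev25}. The customary restriction is finite covering dimension, and it enters twice.
It gives small boundaries through a general position argument \cite{Lin95,Sza15}.
The same argument bounds the number of times that an orbit can meet such a boundary, and this
\emph{topological} small boundary property is what reduces the problem of comparison
to the zero-dimensional case \cite{KerSza20}.

On finite-dimensional spaces, almost finiteness of all free actions was obtained for groups of
local subexponential growth \cite{DowZha23,KerSza20}, for many solvable groups
\cite{ConJacMarSewTuc23}, and then by Kerr and Naryshkin for all countably infinite
elementary amenable groups \cite[Theorem~A]{KerNar21}. Further groups were treated in
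\cite{Nar24,NarPet24}. Recently Glasner and Liu proved comparison for all zero-dimensional
actions of countably infinite amenable groups, and deduced that every free action of such a group with the
topological small boundary property is almost finite \cite{GlaLiu26}.
Their method was extended to ample groupoids in \cite{EleTim26,LiuMaWu26}.
The hypothesis on the group is thus now optimal. Our concern is the hypothesis on the space.

A separable metrizable space is \emph{countable-dimensional} if it is a countable union of
finite-dimensional subspaces. The subspaces are not required to be closed.

\begin{theoremi}\label{T-A}
Let $G$ be a countably infinite amenable group and $X$ a countable-dimensional compact
metrizable space. Then every free continuous action $G\curvearrowright X$ is almost finite.
\end{theoremi}

Every countably infinite amenable group has a free minimal action to which
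Theorem~\ref{T-A} applies but which fails the topological small boundary property
(Proposition~\ref{P-example}).

In fact the dimension needs to be controlled only on a set of positive measure, and in this form the
hypothesis is necessary as well as sufficient.

\begin{theoremi}\label{T-B}
For a free continuous action of a countably infinite amenable group on a compact metrizable
space $X$, the following are equivalent:
\begin{enumerate}
\item the action is almost finite,
\item for every $\eps>0$ there is a closed zero-dimensional set $K\subseteq X$ such that
$\mu(K)>1-\eps$ for every invariant Borel probability measure $\mu$,
\item there is a countable-dimensional $F_\sigma$ set $R\subseteq X$ such that $\mu(R)>0$
for every ergodic invariant Borel probability measure $\mu$.
\end{enumerate}
\end{theoremi}

The proof also reaches some spaces that are not countable-dimensional, whatever the free action.
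It is enough that $X$ have a countable-dimensional $F_\sigma$ subset whose complement contains only
countable-dimensional compact sets, as is the case for Pol's compactum \cite{Pol81} and for its
product with the Cantor set.

Both uses of finite dimension have to be replaced. For small boundaries we abandon general position
and study the closed sets on which a generic continuous function vanishes only on a null set.
Freeness implies that a closed set has this property as soon as its intersections with a dense family of
zero sets do (Lemma~\ref{L-slender}). Only two translates are compared at a time, and no
dimensions are counted.

The boundaries produced in this way are small only in measure, so the reduction to dimension zero
is not available. We use the following instead.

\begin{theoremi}\label{T-C}
Every continuous action of a countable amenable group on a compact metrizable space has
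$5$-comparison.
\end{theoremi}

The strategy behind Theorem~\ref{T-C} is that of Glasner and Liu \cite{GlaLiu26}.
They show that $3a\leq 2b$ implies $a\leq b$ in the clopen type semigroup, and they iterate this
implication to dispose of the very small remainder of a partial matching.
We prove a version in arbitrary dimension with an additive error term (Theorem~\ref{T-halving}).
To control the error we pass to a factor generated by two functions that vanish off the target set.
In this factor, which may be infinite-dimensional and nonfree, all of the boundaries that we need
can be translated into distinct level sets of the two functions, and hence into two copies of the target.
The errors do not accumulate, since each is halved at the following step.
We include a proof of the combinatorial core of the three-to-two implication,
because we need it in a local form.

By \cite[Theorem~12.4]{Ker20} and the classification theorem for simple nuclear $\cZ$-stable
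C$^*$-algebras satisfying the UCT (see \cite{CasEviTikWhiWin21,TikWhiWin17,Tu99}),
we obtain the following.

\begin{corollaryi}
Let $G\curvearrowright X$ be a free minimal action of a countably infinite amenable group on
a compact metrizable space. If $X$ is countable-dimensional, or more generally if
condition \textup{(iii)} of Theorem~\ref{T-B} holds, then $C(X)\rtimes G$ is $\cZ$-stable and
is classified by its Elliott invariant.
\end{corollaryi}

We do not settle two further questions. One is whether Theorem~\ref{T-A} extends to all
compacta with property C, or to all weakly infinite-dimensional ones. The other is whether
mean dimension zero implies the conditions of Theorem~\ref{T-B} for free minimal actions of
arbitrary infinite amenable groups.

After fixing notation in Section~\ref{S-preliminary}, we treat small boundaries in
Section~\ref{S-SBP}. Section~\ref{S-lemmas} prepares for Section~\ref{S-comparison}, where
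the three theorems are proved. The example is in Section~\ref{S-example}.

\section{Terminology and notation}\label{S-preliminary}

Throughout, $G$ is a countable amenable group with identity $e$, acting continuously on a nonempty
compact metrizable space $X$. For a function $f$ on $X$ we put $(sf)(x)=f(s^{-1}x)$.

Write $M_G(X)$ for the set of invariant Borel probability measures and
$\capa_G(A)=\sup_{\mu\in M_G(X)}\mu(A)$ for Borel sets $A$. We call $A$ \emph{null} if $\capa_G(A)=0$.
Since $M_G(X)$ is compact and $\mu\mapsto\mu(A)$ is upper semicontinuous for closed $A$,
\begin{equation}\label{E-cap}
\capa_G\Big(\bigcap\nolimits_n A_n\Big)=\lim_n\capa_G(A_n)
\quad\text{for closed sets }A_1\supseteq A_2\supseteq\cdots .
\end{equation}
In particular, a closed set of capacity less than $\eps$ has an open neighbourhood of capacity
less than $\eps$. The action has the \emph{small boundary property} if the open sets with null
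boundary form a basis.

For $A,B\subseteq X$ we write $A\prec_m B$ if every closed subset of $A$ has a finite open cover
$\{U_i\}$ for which there are $s_i\in G$ and a colouring of the indices by $m+1$ colours such that
the sets $s_iU_i$ of any one colour are pairwise disjoint subsets of $B$.
The action has \emph{$m$-comparison} if $A\prec_m B$ whenever $A$ and $B$ are nonempty open sets
with $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. \emph{Comparison} is the case $m=0$.

A free action is \emph{almost finite} if for every $n\geq1$, finite $K\subseteq G$, and $\delta>0$
there are finitely many open sets $V_i$ and $(K,\delta)$-invariant finite sets $S_i\subseteq G$,
together with subsets $S_i'\subseteq S_i$ satisfying $|S_i'|\leq|S_i|/n$, such that the sets $sV_i$ for $s\in S_i$
are all pairwise disjoint and of diameter less than $\delta$, and
$X\setminus\bigsqcup_i S_iV_i\prec_0\bigsqcup_i S_i'V_i$.
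We use this notion only through the following result.

\begin{theorem}[{\cite[Theorems 5.6 and 6.1]{KerSza20}}]\label{T-KS}
A free action of a countably infinite amenable group on a compact metrizable space is almost finite
if and only if it has the small boundary property and has $m$-comparison for some $m$.
\end{theorem}

A separable metrizable space of dimension $n$ is a union of $n+1$ subspaces of dimension at most zero,
so a countable-dimensional space is a countable union of such subspaces.
We also need the separation theorem \cite[Theorem~1.2.11]{Eng95}: if $N\subseteq X$ has dimension at most zero,
then any two disjoint closed subsets of $X$ have disjoint open neighbourhoods whose union contains $N$.

It will be convenient to compare functions as well as sets, as in \cite{KwaMeyPra25}.
Let $\sU$ and $\sL$ be the sets of bounded functions $X\to\{0,1,2,\dots\}$ which are upper and lower
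semicontinuous, respectively. These are the finite sums of indicator functions of closed sets and of
open sets, respectively. For $f\in\sU$ and $h\in\sL$ we write $f\prec h$ if there are finitely
many closed sets $C_i$ and elements $s_i\in G$ with
\[
f\leq\sum\nolimits_i 1_{C_i}\qquad\text{and}\qquad\sum\nolimits_i 1_{s_iC_i}\leq h .
\]
Relations of this kind can be added, and they can be pulled back along factor maps.
For $f,f'\in\sU$ we write $f\preceq f'$ if $f'\prec h$ implies $f\prec h$ for all $h\in\sL$.
This relation is transitive and holds when $f\leq f'$.

\begin{lemma}\label{L-refine}
Let $A_1,\dots,A_n$ be closed sets and $V_1,\dots,V_m$ open sets with
$\sum_k1_{A_k}\leq\sum_l1_{V_l}$. Then there are closed sets $A_{k,l}$ with $A_k=\bigcup_lA_{k,l}$
such that, for each $l$, the sets $A_{1,l},\dots,A_{n,l}$ are pairwise disjoint subsets of $V_l$.
\end{lemma}

\begin{proof}
We induct on $m$, the case $m=0$ being trivial. Put $f=\sum_k1_{A_k}$ and $h=\sum_{l<m}1_{V_l}$.
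The set $E=\{f>h\}$ is closed and contained in $V_m$, and $f=h+1$ on $E$.
Hence each function $1_{A_k}=f-\sum_{k'\neq k}1_{A_{k'}}$ is lower semicontinuous on $E$.
The sets $A_k\cap E$ thus form a relatively clopen cover of $E$, and we can partition $E$ into closed sets
$E_k\subseteq A_k$. Choose open sets $O_k\supseteq E_k$ whose closures are pairwise disjoint and
contained in $V_m$, and put $A_{k,m}=A_k\cap\overline{O_k}$. Since
$\sum_k1_{A_k\setminus O_k}\leq h$, the inductive hypothesis applies to the sets $A_k\setminus O_k$.
\end{proof}

We record four facts, in which all of the sets $A$ and $A_k$ are closed and $h,h_l\in\sL$.
\begin{enumerate}[label=(F\arabic*)]
\item If $\sum_k1_{A_k}\leq h$, then $\sum_k1_{\overline{U_k}}\leq h$ for some open sets $U_k\supseteq A_k$.
\item If $\sum_k1_{A_k}\prec h_1+\dots+h_m$, then each $A_k$ is a finite union of closed pieces $C$,
each equipped with an element $s_C\in G$ and an index $l_C$, so that for every $l$ we have
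$\sum_{l_C=l}1_{s_CC}\leq h_l$. The sum runs over the pieces of all of the $A_k$.
\item $f+1_A\preceq f+1_{sA}$ for all $f\in\sU$ and $s\in G$.
\item If $\sum_k1_{A_k}\prec h$, then $\sum_k1_{\overline{U_k}}\prec h$ for some open sets $U_k\supseteq A_k$.
\end{enumerate}
Fact (F1) follows from compactness. For (F2), use (F1) to enlarge the sets witnessing the relation
to open sets, and then apply Lemma~\ref{L-refine} once before translating and once after.
Facts (F3) and (F4) follow from (F1) and (F2). So does the observation that, for $A$ closed and $B$ open,
$1_A\prec(m+1)1_B$ implies $A\prec_mB$.

\section{Small boundaries}\label{S-SBP}

In this section $G$ is infinite and the action is free. Write $Z(f)$ for the zero set of a function $f$
in the Banach space $C(X,\Rb)$. We call a closed set $K\subseteq X$ \emph{slender} if
$K\cap Z(f)$ is null for a dense set of $f$. Closed null sets are slender, and so are translates of slender sets.

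For closed $K$ and $\eps>0$, the set
\begin{equation}\label{E-open}
\{f\in C(X,\Rb):\capa_G(K\cap Z(f))<\eps\}
\end{equation}
is open, as one sees by applying \eqref{E-cap} to the sets $K\cap\{|f|\leq1/n\}$.
By the Baire category theorem, $K$ is slender if and only if these sets are all dense,
and in that case $K\cap Z(f)$ is null for a comeagre set of $f$.

\begin{lemma}\label{L-slender}
Let $K$ be a closed set such that $K\cap Z(f)$ is slender for a dense set of $f$. Then $K$ is slender.
\end{lemma}

\begin{proof}
Fix $s\in G\setminus\{e\}$, a closed set $O$ with $O\cap sO=\emptyset$, and $\eps>0$. The set
\[
W(s,O,\eps)=\{f:\capa_G(O\cap K\cap Z(f)\cap s^{-1}Z(f))<\eps\}
\]
is open for the same reason as \eqref{E-open}. To see that it is dense, it suffices to
approximate a function $f$ for which $K'=K\cap Z(f)$ is slender. Since $sK'$ is slender, there
is an $f'$ as close to $f$ as we wish such that $sK'\cap Z(f')$ is null. Take a continuous
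$\lambda:X\to[0,1]$ which is $0$ on $O$ and $1$ on $sO$, and put $f''=(1-\lambda)f+\lambda f'$.
Then $\|f''-f\|\leq\|f'-f\|$, and the set
\[
O\cap K\cap Z(f'')\cap s^{-1}Z(f'')\subseteq K'\cap s^{-1}Z(f')
\]
is null. This proves density.

By freeness, for each $s\neq e$ the space $X$ is covered by finitely many sets $O$ as above.
Thus for a comeagre set of $f$ the sets $K\cap Z(f)\cap s^{-1}Z(f)$ are null for all $s\neq e$.
For such an $f$, the translates of $K\cap Z(f)$ by distinct group elements have null intersections.
As $G$ is infinite, $K\cap Z(f)$ is null.
\end{proof}

\begin{lemma}\label{L-countable}
Every closed countable-dimensional subset of $X$ is slender.
\end{lemma}

\begin{proof}
We first check that if $N\subseteq X$ has dimension at most zero, then the functions with no zero in $N$
are dense. Given $f$ and $\eta>0$, the separation theorem provides disjoint open sets
$U_+\supseteq\{f\geq\eta\}$ and $U_-\supseteq\{f\leq-\eta\}$ whose union contains $N$.
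Take a continuous $\lambda:X\to[0,\eta]$ with zero set $L=X\setminus(U_+\cup U_-)$.
The function which equals $\pm(\max(|f|-\eta,0)+\lambda)$ on $U_\pm$ and $0$ on $L$ is
continuous, has zero set $L$, and lies within $2\eta$ of $f$.

Now let $K_0=\bigcup_{n\geq1}N_n$ be closed, where each $N_n$ has dimension at most zero, and
suppose that $K_0$ is not slender. Given a closed set $K_{n-1}$ which is not slender,
Lemma~\ref{L-slender} yields a nonempty open set of functions $f$ for which $K_{n-1}\cap Z(f)$ is
not slender. Choose such an $f$ with no zero in $N_n$ and put $K_n=K_{n-1}\cap Z(f)$.
The compact sets $K_0\supseteq K_1\supseteq\cdots$ are nonempty, as they are not slender.
But their intersection misses every $N_n$ and is therefore empty, a contradiction.
\end{proof}

\begin{theorem}\label{T-SBP}
Suppose that there is a countable-dimensional $F_\sigma$ set $R\subseteq X$ such that every compact
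subset of $X\setminus R$ is null or countable-dimensional. Then the action has the small boundary property.
\end{theorem}

\begin{proof}
Write $R=\bigcup_{n\geq1}K_n$ with each $K_n$ closed. By Lemma~\ref{L-countable}, for a comeagre set
of $f$ the sets $K_n\cap Z(f)$ are all null. Fix such an $f$ and an $\eps>0$, and choose open sets
$O_n\supseteq K_n\cap Z(f)$ with $\sum_n\capa_G(O_n)<\eps$. The compact set
$Z(f)\setminus\bigcup_nO_n$ is disjoint from $R$, and so it is slender. Consequently
$\capa_G(Z(f)\cap Z(f'))<\eps$ for a dense set of $f'$. As $\eps$ was arbitrary, $Z(f)$ is slender.
Lemma~\ref{L-slender} now shows that $X$ is slender.

Given an open set $U$ and a point $x\in U$, we can therefore find an $f$ which is positive at $x$,
negative on $X\setminus U$, and has null zero set. Then $\{f>0\}$ is a neighbourhood of $x$
in $U$ with null boundary.
\end{proof}

\section{Four lemmas}\label{S-lemmas}

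Freeness is no longer assumed. The first lemma is the usual exhaustion argument from ergodic theory.

\begin{lemma}\label{L-exhaust}
Let $H$ be a subgroup of $G$. Let $A$ be closed and $B$ open, with $\mu(A)<\mu(B)$ for all $\mu\in M_H(X)$.
For every $\eps>0$ there is a closed set $A'\subseteq A$ with $\capa_H(A')<\eps$ such that
$1_{A'}\prec h$ implies $1_A\prec1_B+h$ for all $h\in\sL$.
\end{lemma}

\begin{proof}
List the elements of $H$ as $s_1,s_2,\dots$, with repetitions if necessary. Starting with $A_0=A$ and
$B_0=B$, define closed sets $A_i$ and open sets $B_i$ by
\[
A_i=A_{i-1}\setminus s_i^{-1}B_{i-1},\qquad B_i=B_{i-1}\setminus s_iA_{i-1}.
\]
For $\mu\in M_H(X)$ the difference $\mu(B_i)-\mu(A_i)$ does not depend on $i$, so
$\mu(\bigcap_iB_i)>0$. No $H$-orbit meets both $\bigcap_iA_i$ and $\bigcap_iB_i$. Hence
$\mu(\bigcap_iA_i)=0$ for all ergodic $\mu$, and thus for all $\mu\in M_H(X)$.
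By \eqref{E-cap} we can take $A'=A_n$ with $\capa_H(A_n)<\eps$.

It remains to show that $1_{A_i}\prec1_{B_i}+h$ implies $1_{A_{i-1}}\prec1_{B_{i-1}}+h$.
By (F4) there is an open set $O\supseteq A_i$ with $1_{\overline O}\prec1_{B_i}+h$.
The closed set $A_{i-1}\setminus O$ is carried by $s_i$ into $B_{i-1}\setminus B_i$,
so we may add it to the sets witnessing this relation.
\end{proof}

Next we convert a bound on averages into a subequivalence, with a constant that depends only on the
number of generators. The device of rounding cumulative flows comes from the theory of
discrete load balancing (see \cite{AkbBerSau16}).

\begin{lemma}\label{L-round}
Let $H$ be the subgroup generated by a nonempty finite symmetric set $S\subseteq G$. Let
$\alpha:X\to[0,\infty)$ be continuous with $\int\alpha\,d\mu<1$ for all $\mu\in M_H(X)$.
Then $\lfloor\alpha\rfloor\preceq7|S|\cdot1_X$.
\end{lemma}

\begin{proof}
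The average $\beta$ of the translates of $\alpha$ over a suitable F{\o}lner set of $H$ satisfies $\beta<1$
everywhere, for otherwise a limit of empirical measures would violate the hypothesis.
By telescoping along words in $S$ we can write
\[
\beta-\alpha=\sum_{s\in S}(s\theta_s-\theta_s)
\]
with each $\theta_s$ continuous. Adding constants, we may assume that $\theta_s>0$.

Choose $0=t_0<t_1<\dots<t_N=1$ so that $(t_k-t_{k-1})\theta_s\leq1$ for all $k$ and $s$, and so that
$t_k/t_l$ is irrational for $1\leq k<l\leq N$. Put $n_{s,k}=\lfloor t_k\theta_s\rfloor$.
Then $n_{s,k}-n_{s,k-1}$ is the indicator function of a set $C_{s,k}$.
For $k\geq1$ the function $n_{s,k}$ is locally constant off the set $\{t_k\theta_s\in\Zb\}$, and
for fixed $s$ these sets are pairwise disjoint. Therefore
\begin{equation}\label{E-boundaries}
\sum_{k=1}^N1_{\partial C_{s,k}}\leq2\qquad\text{for every }s\in S.
\end{equation}

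List the pairs $(s,C_{s,k})$ as $(s_1,C_1),\dots,(s_J,C_J)$ in order of nondecreasing $k$.
Define integer-valued upper semicontinuous functions by
\[
f_0=\lfloor\alpha\rfloor+2|S|,\qquad g_j=f_{j-1}-1_{C_j^\circ},\qquad f_j=g_j+1_{s_j\overline{C_j}} .
\]
Suppose that the $j$th pair has index $k$. Since $n_{s,k}\leq t_k\theta_s$ and $n_{s,k-1}\geq t_k\theta_s-2$,
\[
g_j\geq f_0-\sum_sn_{s,k}+\sum_ssn_{s,k-1}\geq\lfloor\alpha\rfloor+t_k(\beta-\alpha)
>(1-t_k)\alpha+t_k\beta-1\geq-1 .
\]
Thus $g_j\in\sU$, and (F3) gives $f_{j-1}\leq g_j+1_{\overline{C_j}}\preceq f_j$.
It follows that $\lfloor\alpha\rfloor\preceq f_J$. Finally, \eqref{E-boundaries} yields
\[
f_J\leq f_0+\sum_s(sn_{s,N}-n_{s,N})+4|S|\leq\beta+7|S|,
\]
and so $f_J\leq7|S|$.
\end{proof}

The third lemma takes the place of a bound on the dimension. We say that an open set $V\subseteq X$
\emph{carries the action} if there are continuous functions $\varphi_1,\varphi_2:X\to[0,\infty)$
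which vanish off $V$ and whose translates together separate the points of $X$.

\begin{lemma}\label{L-thresholds}
Suppose that $V$ carries the action. For $i=1,\dots,n$ let $C_i$ be a closed subset of an open set $O_i$.
Then there are open sets $P_i$ with $C_i\subseteq P_i\subseteq O_i$ and
$\sum_i1_{\partial P_i}\prec2\cdot1_V$.
\end{lemma}

\begin{proof}
The sets $s\{\varphi_l>t\}$ and $s\{\varphi_l<t\}$, for $s\in G$, $l\in\{1,2\}$, and $t>0$, form a subbasis.
By compactness there are sets $P_i$ between $C_i$ and $O_i$ which are finite unions of finite
intersections of these. Again by compactness, $P_i$ still contains $C_i$ after a small change in each
threshold $t$ in the direction that shrinks the corresponding set. We may therefore assume that
no threshold occurs twice in the expressions for $P_1,\dots,P_n$.

The boundary of $P_i$ is covered by the sets $s\{\varphi_l=t\}$ associated to its expression.
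For each $l$, the level sets $\{\varphi_l=t\}$ that arise are pairwise disjoint closed subsets of $V$.
\end{proof}

The last lemma is combinatorial. Fix finite sets $I$ and $L$, along with elements $s_{i,j}\in G$ and
$l_{i,j}\in L$ for $i\in I$ and $j\in\{1,2,3\}$. We regard each $(t,i)\in G\times I$ as a vertex with three
\emph{half-edges}. The $j$th of these has \emph{type} $(i,j)$ and ends at the \emph{slot}
$(s_{i,j}t,l_{i,j})\in G\times L$.

Call $\Omega\subseteq G\times I$ \emph{admissible} if at most two half-edges of its vertices end at any one slot.
Two half-edges which end at the same slot form an \emph{edge}, and a half-edge which belongs to no edge is \emph{lone}.
This makes $\Omega$ into a graph, possibly with loops and multiple edges.
The group $G$ acts on everything by right translation in the first coordinate.

What follows is a local form of the three-to-two implication of \cite{GlaLiu26}.
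Orienting edges by way of short cycles is familiar from the sinkless orientation problem \cite{GhaSu17},
and the acyclic case is a finitary form of the barycentre argument for amenable treeings \cite{Ada90}.

\begin{lemma}\label{L-rule}
There are an integer $R\geq1$ and a rule which, for every admissible $\Omega$ and $v\in\Omega$, selects a half-edge of $v$
in such a way that
\begin{enumerate}
\item the rule commutes with right translations,
\item the selection at $v$ depends only on $v$ and the ball of radius $R$ about $v$ in the graph $\Omega$,
viewed as a subset of $G\times I$,
\item no edge has both of its halves selected.
\end{enumerate}
\end{lemma}

\begin{proof}
By amenability there is a nonempty finite set $F\subseteq G$ with
$|F\cap\tau^{-1}F|>\frac23|F|$ for all $\tau$ of the form $s_{i',j'}^{-1}s_{i,j}$.
Put $r=|F||I|$ and $R=2r+2$.

Label each directed edge by the ordered pair of the types of its halves. These two types are distinct.
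Let $\Fb$ be the free group with one generator for each unordered pair of distinct types, the two
orderings of the pair being read as the generator and its inverse. A walk is determined by its
starting point and its word of labels, and it is nonbacktracking exactly when this word is reduced.
Fix a total order on $\Fb$ which is invariant under both left and right multiplication, as is possible for any free group.

Call $v$ \emph{cyclic} if some nonempty reduced word of length at most $R$ labels a closed walk at $v$.
In this case let $w_v$ be the greatest such word, and select the half-edge by which the corresponding walk leaves $v$.
Write $w_v=au$, where $a$ is the first letter, and let $v'$ be the vertex reached after the first step.
The reduced form of $a^{-1}w_va=ua$ is nonempty, has length at most $R$, and labels a closed walk at $v'$.
Hence $v'$ is cyclic and $w_{v'}\geq a^{-1}w_va$. If $v'$ selected the other half of the same edge,
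then we would likewise have $w_v\geq aw_{v'}a^{-1}$, and so $w_{v'}=ua$.
This is impossible, since $w_{v'}$ would begin with $a^{-1}$ while the reduced form of $ua$ does not.

Now for any $v=(t,i)\in\Omega$ define a probability measure $m_v$ on $\Omega$ as follows.
For each of the $|F|$ elements $g$ with $t\in Fg$, take the uniform measure on the component of $v$ in the
subgraph induced on $\Omega\cap(Fg\times I)$, and let $m_v$ be the average of these measures.
It is supported in, and determined by, the ball of radius $r$ about $v$. If $v$ and $v'$ are adjacent,
then more than two thirds of the terms in the two averages agree, so that
\begin{equation}\label{E-close}
|m_v(Q)-m_{v'}(Q)|<\tfrac13\qquad\text{for all }Q\subseteq\Omega .
\end{equation}

The \emph{branch} of a half-edge of $v$ is the set of endpoints of the nonbacktracking walks of length at most
$r+1$ which leave $v$ by that half-edge. It is empty if the half-edge is lone. If $v$ is not cyclic,
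then its three branches are pairwise disjoint, and we select the first half-edge whose branch has
$m_v$-measure at most $\frac13$.

Properties (i) and (ii) are clear. By what we showed about cyclic vertices, (iii) could fail only for an
edge joining two noncyclic vertices $v$ and $v'$. Let $Q$ and $Q'$ be the branches of its halves at $v$ and $v'$.
Every vertex within distance $r$ of $v'$ lies in $Q\cup Q'$. If both halves were selected, we would thus have
$m_v(Q)\leq\frac13$ and $m_{v'}(Q)\geq1-m_{v'}(Q')\geq\frac23$, contradicting \eqref{E-close}.
\end{proof}

\section{Comparison and almost finiteness}\label{S-comparison}

We begin by transferring Lemma~\ref{L-rule} to $X$. The difficulty is that vertices appear and disappear
as a point moves in $X$. Near a vertex that is about to disappear we direct the edges towards it,
and far from all such vertices the rule of Lemma~\ref{L-rule} is locally constant.

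\begin{lemma}\label{L-select}
Let $I$, $L$, $s_{i,j}$, and $l_{i,j}$ be as in Lemma~\ref{L-rule}. Let $D_i$ for $i\in I$ be closed sets and
$V_l$ for $l\in L$ open sets such that
\begin{equation}\label{E-two}
\sum_{(i,j)\,:\,l_{i,j}=l}1_{s_{i,j}D_i}\leq2\cdot1_{V_l}\qquad\text{for all }l\in L .
\end{equation}
Then $\sum_i1_{D_i}\prec\sum_l1_{V_l}$.
\end{lemma}

\begin{proof}
By (F1) there are continuous functions $\psi_i:X\to[0,1]$, with $\psi_i=1$ on $D_i$, such that \eqref{E-two} still holds with
$W_i=\{\psi_i>0\}$ in place of $D_i$. For every $x\in X$ the set $\Omega_x=\{(t,i):tx\in W_i\}$ is then admissible,
and $\Omega_{gx}=\Omega_xg^{-1}$. Take $R$ and the rule from Lemma~\ref{L-rule}, and put $N=R+2$.

Define continuous functions on $X$ recursively by $d_i^0=0$ and
\[
p_{i,j}^n(x)=\sum_{\substack{(i',j')\neq(i,j)\\ l_{i',j'}=l_{i,j}}}d_{i'}^n(s_{i',j'}^{-1}s_{i,j}x),
\qquad d_i^{n+1}=\min\Big(N\psi_i,\ 1+\min_jp_{i,j}^n\Big).
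\]
The function $d_i^n$ vanishes off $W_i$, and at a point of $W_i$ the sum has at most one nonzero term.
An induction therefore shows that $d_i^n=\min(d_i^{n+1},n)$. As $d_i^{N+1}\leq N$, we have $d_i^{N+1}=d_i^N$.
Write $d_i=d_i^N$ and $p_{i,j}=p_{i,j}^N$, so that
\begin{equation}\label{E-height}
d_i=\min\Big(N\psi_i,\ 1+\min_jp_{i,j}\Big).
\end{equation}

Call $d_i(tx)$ the \emph{height} of the vertex $(t,i)\in\Omega_x$. Then $p_{i,j}(tx)$ is the height of the
neighbour across its $j$th half-edge, or $0$ if this half-edge is lone. By \eqref{E-height},
the heights of adjacent vertices differ by at most $1$, and a vertex with a lone half-edge has height at most $1$.

Put $E_i=D_i\cap\{d_i\geq N-\frac12\}$. If $x\in E_i$, then every vertex within distance $R$ of $(e,i)$
in $\Omega_x$ has height at least $\frac32$, and so has no lone half-edge. For $x'$ near $x$ these vertices and their neighbours
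all belong to $\Omega_{x'}$. Since a slot receives at most two half-edges, the balls of radius $R$ about
$(e,i)$ in $\Omega_x$ and $\Omega_{x'}$ coincide. Consequently the set $E_{i,j}$ of all $x\in E_i$ for which the
rule selects the $j$th half-edge of $(e,i)$ in $\Omega_x$ is closed. Define closed sets
\[
E_{i,j}'=D_i\cap\{p_{i,j}\leq d_i-1\},\qquad C_{i,j}=E_{i,j}\cup E_{i,j}' .
\]
At a point of $D_i\setminus E_i$ we have $d_i<N\psi_i$, and so \eqref{E-height} places this point in some $E_{i,j}'$.
Thus $D_i=\bigcup_jC_{i,j}$. Moreover $s_{i,j}C_{i,j}\subseteq V_{l_{i,j}}$ by \eqref{E-two}.

It remains to show that there is no point $y\in s_{i,j}C_{i,j}\cap s_{i',j'}C_{i',j'}$ when $(i,j)\neq(i',j')$
and $l_{i,j}=l_{i',j'}$. Given such a $y$, put $x=s_{i,j}^{-1}y$ and $x'=s_{i',j'}^{-1}y$.
The $j$th half-edge of $(s_{i,j}^{-1},i)$ and the $j'$th half-edge of $(s_{i',j'}^{-1},i')$ form an edge of $\Omega_y$.
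If $x\in E_{i,j}'$, then $d_{i'}(x')\leq d_i(x)-1\leq N-1$, which excludes both $x'\in E_{i',j'}'$ and $x'\in E_{i',j'}$.
Hence $x\in E_{i,j}$, and by symmetry $x'\in E_{i',j'}$. But then, by equivariance, the rule selects both halves of this edge,
a contradiction.
\end{proof}

\begin{theorem}\label{T-halving}
Suppose that the open set $V$ carries the action. If $f\in\sU$ and $h\in\sL$ satisfy $3f\prec2h$,
then $f\prec h+2\cdot1_V$.
\end{theorem}

\begin{proof}
Write $f=\sum_k1_{A_k}$ with the $A_k$ closed and $h=\sum_{l\in L}1_{V_l}$ with the $V_l$ open.
Apply (F2) to three copies of each $A_k$ and the functions $2\cdot1_{V_l}$, and then apply (F1).
This gives, for each $k$ and each $j\in\{1,2,3\}$, a finite cover $\mathscr C_{k,j}$ of $A_k$ by closed sets $C$.
Each $C$ comes with an open neighbourhood $U_C$, an element $s_C\in G$, and an index $l_C\in L$, and
\begin{equation}\label{E-options}
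\sum_{k,j}\ \sum_{C\in\mathscr C_{k,j},\ l_C=l}1_{s_CU_C}\leq2\cdot1_{V_l}\qquad\text{for all }l\in L .
\end{equation}

By Lemma~\ref{L-thresholds}, for every $k$ and every triple
$c=(C_1,C_2,C_3)\in\prod_j\mathscr C_{k,j}$ we can choose an open set $P_{k,c}$ between
$\bigcap_jC_j$ and $\bigcap_jU_{C_j}$, in such a way that $\sum_{k,c}1_{\partial P_{k,c}}\prec2\cdot1_V$.
By (F4) there are open sets $O_k\supseteq\bigcup_c\partial P_{k,c}$ with
$\sum_k1_{\overline{O_k}}\prec2\cdot1_V$.

The sets $P_{k,c}$ induce a relatively clopen cover of $A_k\setminus O_k$. We can thus partition
$A_k\setminus O_k$ into closed sets $D_{k,c}\subseteq P_{k,c}$. For $i=(k,c)$ put $s_{i,j}=s_{C_j}$ and $l_{i,j}=l_{C_j}$.
For fixed $k$, $j$, and $C\in\mathscr C_{k,j}$, the sets $D_{k,c}$ with $C_j=C$ are pairwise disjoint subsets of $U_C$.
Hence \eqref{E-options} implies \eqref{E-two}, and Lemma~\ref{L-select} gives $\sum_i1_{D_i}\prec h$.
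Since $f\leq\sum_i1_{D_i}+\sum_k1_{\overline{O_k}}$, the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-C}]
Let $A$ be closed and $B$ open, with $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. It suffices to show that $1_A\prec6\cdot1_B$.

We have $GB=X$, for otherwise $X\setminus GB$ would support an invariant measure.
Also, as $H$ ranges over the finitely generated subgroups of $G$, the compact sets $\{\mu\in M_H(X):\mu(A)\geq\mu(B)\}$
form a downward directed family with empty intersection. We can therefore find a finite symmetric set
$S\subseteq G$, generating a subgroup $H$, such that $SB=X$ and $\mu(A)<\mu(B)$ for all $\mu\in M_H(X)$.
Choose a continuous function $\varphi:X\to[0,1]$ which vanishes off $B$ and satisfies $S\{\varphi=1\}=X$.
Choose $k\geq1$ with $2^k\geq7|S|^2$.

Apply Lemma~\ref{L-exhaust} with $\eps=3^{-k}|S|^{-1}$ to get a closed set $A'$. We need only show that $1_{A'}\prec5\cdot1_B$.
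By \eqref{E-cap} there is a continuous function $\chi\geq1_{A'}$ with $\int\chi\,d\mu<\eps$ for all $\mu\in M_H(X)$.
Put $\alpha=\varphi\sum_{s\in S}s\chi$. Then $\alpha$ vanishes off $B$, and $\int3^k\alpha\,d\mu<1$ for all $\mu\in M_H(X)$.
By (F3),
\begin{equation}\label{E-alpha}
1_{A'}\leq\sum_{s\in S}1_{A'\cap s^{-1}\{\varphi=1\}}\preceq\sum_{s\in S}1_{sA'\cap\{\varphi=1\}}\leq\lfloor\alpha\rfloor .
\end{equation}

Let $Y$ be the factor of $X$ generated by $\alpha$ and $\varphi$, that is, the image of the map
$x\mapsto(\alpha(tx),\varphi(tx))_{t\in G}$ with the shift action. Regard $\alpha$ and $\varphi$ as functions on $Y$.
The open set $V=\{\varphi>0\}\subseteq Y$ carries the action on $Y$, and its preimage in $X$ lies in $B$.
As $H$ is amenable, every measure in $M_H(Y)$ lifts to one in $M_H(X)$. We may thus apply Lemma~\ref{L-round}
to $3^k\alpha$ on $Y$, which gives
\[
3^k\lfloor\alpha\rfloor\leq\lfloor3^k\alpha\rfloor\preceq7|S|\cdot1_Y\prec7|S|^2\cdot1_V\leq(2^k+4)1_V .
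\]
For $j\geq1$, Theorem~\ref{T-halving} with $h=(2^{j-1}+2)1_V$ shows that
\[
3^j\lfloor\alpha\rfloor\prec(2^j+4)1_V\quad\Longrightarrow\quad3^{j-1}\lfloor\alpha\rfloor\prec(2^{j-1}+4)1_V .
\]
After $k$ steps we arrive at $\lfloor\alpha\rfloor\prec5\cdot1_V$ on $Y$. Pulling this back to $X$ and using \eqref{E-alpha},
we get $1_{A'}\prec5\cdot1_B$.
\end{proof}

By Theorems~\ref{T-C} and \ref{T-KS}, every free action of a countably infinite amenable group which satisfies the hypothesis of
Theorem~\ref{T-SBP} is almost finite. This justifies the assertion made after Theorem~\ref{T-B}.

\begin{proof}[Proof of Theorems~\ref{T-A} and \ref{T-B}]
Theorem~\ref{T-A} is the case $R=X$ of the implication (iii)$\Rightarrow$(i) in Theorem~\ref{T-B}, so we prove the latter theorem.

(iii)$\Rightarrow$(i). The set $GR$ is a countable-dimensional $F_\sigma$ set. It has full measure for every ergodic
invariant measure, so its complement is null. Thus $GR$ satisfies the hypothesis of Theorem~\ref{T-SBP}, and the action is almost finite.

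(i)$\Rightarrow$(ii). By Theorem~\ref{T-KS} there is a countable basis $\{U_n\}$ of open sets with null boundaries.
Given $0<\eps<1$, choose open sets $O_n\supseteq\partial U_n$ with $\sum_n\capa_G(O_n)<\eps$, and put $K=X\setminus\bigcup_nO_n$.
The sets $U_n\cap K$ form a clopen basis for $K$, and $\mu(K)>1-\eps$ for all $\mu\in M_G(X)$.

(ii)$\Rightarrow$(iii) is immediate.
\end{proof}

\section{An example}\label{S-example}

A closed set $C$ is \emph{topologically small} if there is an $n$ such that $s_1C\cap\dots\cap s_nC=\emptyset$
for all distinct $s_1,\dots,s_n\in G$. Such sets are stable under finite unions and passage to closed subsets.
The topological small boundary property requires a basis of open sets whose boundaries are topologically small.
The following construction, of a standard type, separates this property from the hypothesis of Theorem~\ref{T-A}.

\begin{proposition}\label{P-example}
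If $G$ is infinite, then it has a free minimal action on a countable-dimensional compact metrizable space
which fails the topological small boundary property.
\end{proposition}

\begin{proof}
Take a free minimal action of $G$ on a Cantor set $Z$ \cite{HjoMol06}, and points $z_0,z_1,\dots$ in distinct orbits.
Choose pairwise disjoint nonempty clopen sets $O_n\subseteq Z\setminus\{z_0\}$, for $n\geq1$, which converge to $z_0$.
Choose sets $F_n\subseteq G$ with $|F_n|=n$, and clopen neighbourhoods $U_n$ of $z_n$, such that the sets $sU_n$ for $s\in F_n$
are pairwise disjoint subsets of $O_n$. Partition $U_n\setminus\{z_n\}$ into nonempty clopen sets $U_{n,k}$, for $k\geq1$,
which converge to $z_n$, and let $(a_{n,k})_k$ be a dense sequence in $[0,1]^{F_n}$.
Define $\varphi:Z\to[0,1]$ to be $a_{n,k}(s)$ on $sU_{n,k}$ for $s\in F_n$, and $0$ elsewhere.
This function is continuous at every point outside the countable set $\Delta=\{z_0\}\cup\bigcup_nF_nz_n$,
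which meets each orbit in a finite set.

Let $X\subseteq Z\times[0,1]^G$ be the closure of
\[
X_0=\{(z,(\varphi(sz))_{s\in G}):z\in Z\setminus G\Delta\},
\]
with the free action $t(z,y)=(tz,(y(st))_{s\in G})$. If $(z,y)\in X$ and $sz\notin\Delta$, then $y(s)=\varphi(sz)$.
Thus the fibres of $X\to Z$ over $Z\setminus G\Delta$ are singletons, and the countably many other fibres are finite-dimensional.
As $X_0$ is homeomorphic to $Z\setminus G\Delta$, the space $X$ is countable-dimensional.
A nonempty closed invariant subset of $X$ projects onto $Z$ and hence contains $X_0$, so the action is minimal.
The coordinates indexed by $F_n$ identify the fibre over $z_n$ with the whole cube $[0,1]^{F_n}$.

If the topological small boundary property held, then there would be an open set $U$ with topologically small boundary
which contains $\{(z,y)\in X:y(e)=0\}$ and whose closure misses $\{(z,y)\in X:y(e)=1\}$.
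For each $s\in F_n$, the set $s^{-1}\partial U$ separates the two faces of this cube in the direction $s$.
Closed sets separating the $n$ pairs of opposite faces of an $n$-cube have a common point \cite[Theorem~1.8.1]{Eng95}.
Hence $\bigcap_{s\in F_n}s^{-1}\partial U\neq\emptyset$ for every $n$, a contradiction.
\end{proof}

\end{document}
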